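\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Cauchy fluctuations of the minimum in branching Brownian motion and in log-correlated Gaussian fields}
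\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $M_t$ be the minimum at time $t$ of branching Brownian motion, or of a $\star$-scale invariant Gaussian field in any dimension, and let $Z_\infty$ be the limit of the derivative martingale. Maillard and Pain conjectured that the randomly shifted Gumbel limit of $M_t$ is followed by a universal Cauchy term of order $1/\sqrt t$. We give this statement a precise form and prove it for both models:
\[
M_t=\frac32\log t-\log(c_*Z_\infty)-G_t+\frac{\cC_t}{\sqrt t}.
\]
Here $G_t$ is the standard Gumbel variable giving the quantile of $M_t$ in its conditional law at time $t/2$. The variable $\cC_t$ converges to a Cauchy law with scale $2\sqrt\pi$ and an explicit centre, and is asymptotically independent of $(Z_\infty,G_t)$. The conjectured scale, proportional to $Z_\infty$, thus has to be corrected.

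More generally, we find up to $o(1/\sqrt t)$ the conditional law of the minimum, and the conditional Laplace functional of the extremal process, at any time $at$ with $0<a<1$. The answer is the same for all these models, and its centring constant tends to the Ebert--van Saarloos constant as $a\to0$.
\end{abstract}

\section{Introduction}

Branching Brownian motion (BBM) and log-correlated Gaussian fields are the two standard families in the F-KPP universality class. In both, the minimum at time $t$ is to leading order a sum of three terms \cite{Bra,LS,Mad}: the deterministic value $\frac32\log t$, a random shift created in the first units of time, and a Gumbel variable created in the last ones. Maillard and Pain \cite{MP1} discovered that the long period in between also leaves a trace. It makes the derivative martingale of BBM fluctuate on the scale $1/\sqrt t$, with a 1-stable limit. They conjectured that it moves the minimum by a Cauchy variable of the same order, that this term is universal, and that it is directly related to the deterministic $1/\sqrt t$ correction of F-KPP fronts. In this paper we identify this term for both families.

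\subsection{Definitions and assumptions}

We use the normalisation of \cite{MP1}. Each model defines a random measure $\nu_t$ on $\R$, and $(\cF_t)$ is the natural filtration of the model.

\emph{Model B.} Starting from one particle at $0$, particles move as Brownian motions with variance $1$ and drift $1$. At rate $1/(2\E[N-1])$, each is replaced by an independent number of particles distributed as $N$. We assume $N\ge1$, $\E N>1$ and $\E N^2<\infty$. The measure $\nu_t$ is the counting measure of the positions at time $t$.

\emph{Model G.} Let $d\ge1$. Let $k\colon\R^d\to[0,1]$ be smooth, positive definite, radial and radially non-increasing, with $k(0)=1$ and support in the unit ball. Let $X_t(x)$ be the continuous Gaussian field with
\[
\E X_t(x)=t,\qquad \operatorname{Cov}(X_s(x),X_t(x'))=\int_0^{s\wedge t}k\big(\e^{r/2d}(x-x')\big)\dd r .
\]
Thus $(t-X_t)/\sqrt{2d}$ is the usual $\star$-scale invariant field, cut off at the scale $\e^{-t/2d}$. The measure $\nu_t$ is the image under $X_t$ of the measure $\e^{t/2}\dd x$ on $[0,1]^d$.

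In both models we set
\[
M_t=\min\operatorname{supp}\nu_t,\qquad W_t=\int \e^{-x}\nu_t(\mathrm dx),\qquad Z_t=\int x\e^{-x}\nu_t(\mathrm dx).
\]
We use the following known facts:
\begin{gather}
W_t\to0\quad\text{and}\quad Z_t\to Z_\infty\in(0,\infty)\quad\text{a.s.},\label{K1}\\
\P(Z_\infty>x)\le C/x,\quad x>0,\label{K2}\\
\P\big(M_t>\tfrac32\log t+z\big)\to\E\exp(-c_*\e^zZ_\infty),\quad z\in\R,\quad\text{for some }c_*>0.\label{K3}
\end{gather}
For Model B, see \cite{Bra,LS,BBS} and \cite[Section 1.1]{MP1}. For Model G, they are due to \cite{DRSV1}, to \cite{Won} together with \cite{DRSV2}, and to \cite{Mad}, respectively. In Model G, moreover, $\e^{t/2}X_t\e^{-X_t}\dd x$ converges to a stationary random measure $Z$, the critical chaos, and
\begin{equation}\label{K4}
X_{s+t}(x)=X_s(x)+X'_t(\e^{s/2d}x),\qquad Z(\mathrm dx)=\e^{-X_s(x)}Z'(\e^{s/2d}\mathrm dx),
\end{equation}
where $(X',Z')$ is a copy of $(X,Z)$ independent of $\cF_s$ \cite{DRSV1}.

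\subsection{Results}

Conjecture 1 of \cite{MP1} reads
\begin{equation}\label{conj}
M_t\overset{\rm law}{=}\frac32\log t-\log(c_*Z_\infty)-G+\frac{S_{Z_\infty}}{\sqrt t}+o\Big(\frac1{\sqrt t}\Big),
\end{equation}
where $G$ is standard Gumbel, $S$ is a Cauchy process, and $Z_\infty$, $G$, $S$ are independent. It is stated informally there, with a pointer to mod-$\phi$ convergence \cite{DKN}. A translation by $O(1/\sqrt t)$ changes the Gumbel law by $O(1/\sqrt t)$ in total variation, so a free choice of $G$ could absorb the Cauchy term with high probability. We therefore tie $G$ to the process. Let $\bar F_t(y)=\P(M_t>y\mid\cF_{t/2})$ and define $G_t$ by
\[
\exp(-\e^{-G_t})=\bar F_t(M_t).
\]
The function $\bar F_t$ is continuous (for Model G, see the proof of Lemma~\ref{lem:cube}). Hence $G_t$ is exactly standard Gumbel and is independent of $\cF_{t/2}$.

The constants below are expressed through $\omega(r)=(1-r)^{-3/2}$ and $\varpi(\mathrm dr)=\mathrm dr/\sqrt{2\pi r^3}$:
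\[
\kappa(a)=\sqrt{\frac2\pi}\,\frac{2a-1}{\sqrt{a(1-a)}},\qquad
\mu(a)=3\sqrt{2\pi}-\int_0^a\big[\omega\log\omega-(\omega-1)\log(\omega-1)\big]\dd\varpi .
\]

\begin{thm}\label{thm1}
In Models B and G, define $\cC_t$ by
\[
M_t=\frac32\log t-\log(c_*Z_\infty)-G_t+\frac{\cC_t}{\sqrt t}.
\]
Then $(Z_\infty,G_t,\cC_t)$ converges in law to a triple $(Z_\infty,G,\cC)$ of independent variables, and
\[
\E\,\e^{i\xi\cC}=\exp\big(-2\sqrt\pi\,|\xi|+i\mu(1/2)\,\xi\big).
\]
\end{thm}

The next theorem explains the choice of the time $t/2$ and covers the whole extremal process. A \emph{test function} is a bounded Lipschitz function $\phi\ge0$ that vanishes on $[0,\infty)$.

\begin{thm}\label{thm2}
In Models B and G, fix $a\in(0,1)$ and let $\theta_t=1+\kappa(a)/\sqrt t$. There are $\cF_{at}$-measurable random variables $\ell_t$ with the following properties.
\begin{enumerate}
\item[(i)] We have
\[
\sup_{y\in\R}\Big|\P(M_t>y\mid\cF_{at})-\exp\big(-\e^{\theta_t(y-\ell_t)}\big)\Big|=o_\P(1/\sqrt t).
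\]
\item[(ii)] For each test function $\phi$ there is $A_\phi\ge0$, not depending on $a$, such that for fixed $z$ and $y=\frac32\log t+z$,
\[
\E\Big[\e^{-\int\phi(x-y)\nu_t(\mathrm dx)}\Bigm|\cF_{at}\Big]=\exp\Big(-\big(c_*^{-1}A_\phi\,\e^{y-\ell_t}\big)^{\theta_t}\Big)+o_\P(1/\sqrt t).
\]
\item[(iii)] Let $Y_t=\sqrt t\,\big(\ell_t-\frac32\log t+\log(c_*Z_\infty)\big)-\frac12\kappa(a)\log t$. Then $(Z_\infty,\ell_t-M_t,Y_t)$ converges in law to a triple $(Z_\infty,G,Y^{(a)})$ of independent variables, where $G$ is standard Gumbel and
\[
\log\E\,\e^{i\xi Y^{(a)}}=-\sqrt{\frac{2\pi}a}\,|\xi|-\kappa(a)\Big(\frac\pi2|\xi|-i\xi\log|\xi|\Big)+i\mu(a)\xi .
\]
\end{enumerate}
\end{thm}

Property (i) determines $\ell_t$ up to $o_\P(1/\sqrt t)$. The function $\kappa$ vanishes only at $a=1/2$. At that time, and only then, the conditional law is a translate of the standard Gumbel law and its location has symmetric fluctuations. By (ii), the same translation then acts on the entire limiting extremal process, which for BBM is the decorated Poisson process of \cite{ABBS,ABK}.

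\begin{rem}
The limit $\cC$ has the law of $S_{Z_\infty}/Z_\infty$, not that of $S_{Z_\infty}$. The factor comes from the logarithm in \eqref{conj}. Theorem~\ref{thm1} proves the conjecture with this correction and with the above choice of $G$.
\end{rem}

\begin{rem}
As $a\uparrow1$, we have $\kappa(a)\to\infty$ while $\mu(1)$ is finite. So $Y^{(a)}$ converges in the mod-$\phi$ sense, relative to totally asymmetric 1-stable laws, and the limiting function is again Cauchy:
\[
\E\big[\e^{i\xi Y^{(a)}}\big]\,\e^{\kappa(a)(\frac\pi2|\xi|-i\xi\log|\xi|)}\longrightarrow\e^{-\sqrt{2\pi}|\xi|+i\mu(1)\xi}.
\]
We make no claim about the characteristic function of $M_t$ itself at frequencies of order $\sqrt t$.
\end{rem}

\begin{rem}
The value $\mu(0)=3\sqrt{2\pi}$ is the constant of Ebert and van Saarloos \cite{EvS} in our normalisation. For binary BBM, the unconditional law of $M_t-\frac32\log t$ is its limit translated by $3\sqrt{2\pi/t}$, up to $O(t^{-1+\varepsilon})$ \cite{NRR}. This does not conflict with Theorem~\ref{thm1}, which ignores events of probability of order $1/\sqrt t$.
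\end{rem}

\subsection{Comments and heuristics}

According to \cite{MP1,MP2}, particles that come exceptionally low at time $rt$ produce a 1-stable noise with intensity $\varpi(\mathrm dr)$. Such a particle contributes with weight $1$ to $Z_\infty$. If $r<1$, it contributes with weight $\omega(r)$ to the intensity of the extremes at time $t$. The location $\ell_t$ only sees the noise before time $at$, so its net weight relative to $Z_\infty$ is
\[
k_a(r)=\omega(r)\1_{r<a}-1 .
\]
The skewness is proportional to $\int k_a\dd\varpi=\kappa(a)$. The noise after time $at$ is averaged out and changes the scale of the Gumbel law by the same amount. The measure $\omega\dd\varpi$ is invariant under $r\mapsto1-r$, and this is why both effects vanish at $a=1/2$.

The proof does not follow these particles. Instead, we show that expectations of multiplicative functionals solve a heat equation with a source confined to a thin layer. In that layer the solution is close to a travelling wave with some amplitude $\lambda$, and the source has first moment $\lambda\log\lambda$, up to a linear term. For real $\lambda$ this moment produces the Ebert--van Saarloos constant. For imaginary $\lambda$ it is a 1-stable exponent. The deterministic and the random corrections thus come from one formula.

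\paragraph{Further outlook.}
We expect the same statements for branching random walks and for the planar discrete Gaussian free field, and under weaker moment assumptions on $N$. These cases are not treated here.

\subsection{Related literature}

The study of $1/\sqrt t$ fluctuations of the front began with Mueller and Munier \cite{MM}. The theorem of \cite{MP1} was extended to branching random walks in \cite{BIM,HRS}, and to general functionals of the front of BBM in \cite{MP2}. For BBM, our Proposition~\ref{prop:before} is essentially a form of the main theorem of \cite{MP2}. Stable fluctuations of large level sets of the limiting extremal process were derived from the F-KPP equation in \cite{MRR}. See \cite{CP} for recent work on the limits of additive martingales.

On the deterministic side, the $1/\sqrt t$ term was proved in \cite{NRR} and refined in \cite{Gra}. For the minimum of binary BBM, the expansion behind Proposition~\ref{prop:after} corresponds to the outer expansion of these papers. Treating the nonlinearity as a source attached to the front is an idea of Berestycki, Brunet and Derrida \cite{BBD}. That log-correlated fields should obey an effective F-KPP equation was argued by Carpentier and Le Doussal \cite{CLD}. The splitting into independent boxes with buffer zones is standard, see \cite{BDZ,DRZ}. We give proofs that cover both models at once and do not use \cite{MP2,NRR}.

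\subsection{Organization of the paper}

Section~\ref{sec:strategy} reduces the theorems to three propositions. Section~\ref{sec:prelim} contains the estimates that depend on the model. The propositions are proved in Sections~\ref{sec:wave}, \ref{sec:after} and \ref{sec:before}. Appendix~\ref{app} collects some explicit formulae.

The constants $c,C>0$ may depend on the model, on $a$ and on $\phi$. When the large parameter is $T$, we write $x=O^*(y)$ if $|x|\le C_\eta T^\eta y$ for every $\eta>0$. We denote by $B$ a standard Brownian motion and by $p_u$ the density of $B_u$. We set
\[
q_u(x,y)=p_u(x-y)-p_u(x+y),\qquad j_u(x)=-p_u'(x)=\frac xu\,p_u(x),
\]
with $j_u=0$ for $u\le0$.

\section{Strategy of the proof of Theorem~\ref{thm2}}\label{sec:strategy}

The first proposition describes $Z_\infty$ as seen from time $at$.

\begin{prop}\label{prop:wave}
There is $b_0\in\R$ such that the following holds with $\psi(\lambda)=\lambda(\log\lambda+b_0)$ and $\psi(0)=0$. If $a\in(0,1]$, $\re\lambda\ge0$ and $\lambda=O(\sqrt t)$, then
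\[
\E[\e^{-\lambda Z_\infty}\mid\cF_{at}]-\exp\big(-\lambda Z_{at}+\psi(\lambda)W_{at}\big)\to0\quad\text{in probability.}
\]
\end{prop}

The second does the same for the extremes. For $a\in(0,1)$ and $x>0$, let $g_0(x)=\sqrt{2\pi}\,j_{1-a}(x)$ and
\[
g_1(x)=\int_0^\infty(j_{1-a-u}-j_{1-a})(x)\,\psi(u^{-3/2})\dd u,\qquad
g_2(x)=\int_0^\infty(j_{1-a-u}-j_{1-a})(x)\,u^{-3/2}\dd u .
\]
These functions are bounded and Lipschitz (Appendix~\ref{app}). We extend them to $x\le0$ by their limits at $0$, and set
\[
\cI_t=\int\e^{-x}\big(\sqrt t\,g_0-g_1\big)\Big(\frac x{\sqrt t}\Big)\nu_{at}(\mathrm dx),\qquad
\cJ_t=\int\e^{-x}g_2\Big(\frac x{\sqrt t}\Big)\nu_{at}(\mathrm dx).
\]

\begin{prop}\label{prop:after}
Let $\Theta^y=\1_{M_t>y}$, or let $\Theta^y=\exp(-\int\phi(x-y)\nu_t(\mathrm dx))$ for a test function $\phi$. There is $A\ge0$ such that the following holds for every $a\in(0,1)$. With probability tending to one, for all $y=\frac32\log t+z$ with $-\log t\le z\le\frac1{10}\log t$,
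\[
\Big|\E[\Theta^y\mid\cF_{at}]-\exp\big(-\beta\,\cI_t+\beta\log\beta\;\cJ_t\big)\Big|\le t^{-2/3},\qquad\text{where }\beta=A\e^z .
\]
\end{prop}

The third gives the law of additive functionals of $\nu_{at}$.

\begin{prop}\label{prop:before}
Let $a\in(0,1]$ and $s=at$. Let $F=F_t\colon\R\to\mathbb C$ satisfy $\re F\ge0$ and $|F(0)|+\Lip F=O^*(\sqrt t)$. Set
\[
\Lambda(r)=2\int_0^\infty j_{s-r}(y)F(y)\dd y .
\]
Let $\chi\colon[0,a]\to i\R$ be Lipschitz with $\chi(0)=0$, and let $\re\lambda_*\ge0$. Assume that $\chi$ and $\lambda_*$ do not depend on $t$, and that
\begin{gather}
\Lambda(r)=\sqrt t\,\chi(r/t)+O^*\big(\sqrt{t/(s-r)}\big)\quad\text{uniformly in }r\in[0,s-1],\label{H1}\\
\Lambda(0)-\frac1{\sqrt t}\int_0^a\psi(\sqrt t\,\chi)\dd\varpi=\lambda_*+O^*(t^{-1/2}).\label{H2}
\end{gather}
Then $\E\exp(-\int\e^{-x}F(x)\nu_s(\mathrm dx))\to\E\,\e^{-\lambda_*Z_\infty}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm2}]
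Write $\kappa=\kappa(a)$.

\emph{Step 1: a law of large numbers.} Let $g$ be real, bounded and Lipschitz, and let $\gamma=2\int_0^\infty j_ag$. For $\xi\in\R$, Proposition~\ref{prop:before} applies to $F(x)=-i\xi(\sqrt t\,g(x/\sqrt t)-\gamma x)$, with $\chi=0$ and $\lambda_*=0$. Hence $\sqrt t\int\e^{-x}g(x/\sqrt t)\nu_{at}(\mathrm dx)-\gamma Z_{at}\to0$ in probability. By \eqref{A4} and \eqref{A6}, in probability,
\begin{equation}\label{LLN}
\sqrt t\,\cJ_t\to-\kappa Z_\infty,\qquad\sqrt t\,W_{bt}\to\sqrt{2/\pi b}\;Z_\infty\quad(0<b\le1).
\end{equation}

\emph{Step 2: the fluctuations of $\cI_t$.} Let $D_t=\sqrt t(\cI_t-Z_\infty)+\frac\kappa2(\log t)Z_\infty$. Fix $\xi,\xi'\in\R$ and set
\[
\lambda=i\xi\sqrt t-\tfrac i2\xi\kappa\log t-i\xi',\qquad
F(x)=-i\xi\sqrt t\,\big(\sqrt t\,g_0-g_1\big)(x/\sqrt t)+\lambda x-\psi(\lambda).
\]
For real $y$ we have
\begin{equation}\label{psii}
\psi(-iy)=-iy(\log|y|+b_0)-\tfrac\pi2|y| .
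\end{equation}
In particular $\re F\ge0$. By Proposition~\ref{prop:wave},
\[
\E\,\e^{i\xi D_t+i\xi'Z_\infty}=\E\exp\Big(-\int\e^{-x}F\dd\nu_{at}\Big)+o(1).
\]
By \eqref{A4}, condition \eqref{H1} holds with $\chi=-i\xi(\omega-1)$, and
\[
\Lambda(0)=-i\xi\sqrt t+2i\xi\int_0^\infty j_ag_1+\lambda-\frac{\psi(\lambda)}{\sqrt t}\,\varpi([a,\infty)).
\]
Since $\psi(\lambda)=\psi(i\xi\sqrt t)+O^*(1)$, the left-hand side of \eqref{H2} equals
\[
2i\xi\int_0^\infty j_ag_1-\tfrac i2\xi\kappa\log t-i\xi'-\frac1{\sqrt t}\int_0^\infty\psi(-i\xi\sqrt t\,k_a)\dd\varpi+O^*(t^{-1/2}).
\]
Insert \eqref{psii}, \eqref{A5} and \eqref{A6}. The terms containing $\log t$ cancel, and so do those containing the non-universal constant $b_0$. Thus \eqref{H2} holds with $\lambda_*=\Psi(\xi)-i\xi'$, where
\[
\Psi(\xi)=\Big(\sqrt{\frac{2\pi}a}+\frac\pi2\kappa\Big)|\xi|+i\xi\big(\kappa\log|\xi|+\mu(a)\big).
\]
Consequently $(Z_\infty,D_t)\to(Z_\infty,S_{Z_\infty})$ in law, where $S$ is an independent L\'evy process with $\E\,\e^{i\xi S_z}=\e^{-z\Psi(\xi)}$. In particular, $\cI_t-Z_\infty=O_\P(\log t/\sqrt t)$.

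\emph{Step 3: the conditional law.} For $\Theta^y=\1_{M_t>y}$, Proposition~\ref{prop:after} and \eqref{K3} now show that $A=c_*$. On the event $\{\cI_t>0\}$, whose probability tends to one, set
\[
\ell_t=\tfrac32\log t-\log c_*-\theta_t^{-1}\log\cI_t .
\]
By \eqref{LLN}, uniformly in the range of Proposition~\ref{prop:after} and for $A>0$,
\[
\beta\cI_t-\beta\log\beta\,\cJ_t=\beta^{\theta_t}\cI_t\,\big(1+(1+|\log\beta|)\,o_\P(1/\sqrt t)\big).
\]
The supremum over $\beta$ of $(1+|\log\beta|)\beta^{\theta_t}\cI_t\exp(-\beta^{\theta_t}\cI_t/2)$ is tight. This proves (ii), with $A_\phi=A$, the case $A=0$ being immediate. It also proves (i) in that range of $y$. Outside the range, (i) follows by monotonicity in $y$.

\emph{Step 4: independence.} Fix $z$ and $\xi$, and consider the bounded martingales
\[
P_r=\P(M_t>\tfrac32\log t+z\mid\cF_r),\qquad N_r=\E[\e^{-i\xi\sqrt tZ_\infty}\mid\cF_r].
\]
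For $b<1$, Step 3 gives $P_{bt}\to\exp(-c_*\e^zZ_\infty)$ in $L^2$. For $b\le1$, Proposition~\ref{prop:wave}, \eqref{psii} and \eqref{LLN} give $|N_{bt}|\to\exp(-|\xi|\sqrt{\pi/2b}\,Z_\infty)$. Hence $\E|N_t-N_{bt}|^2=\E|N_t|^2-\E|N_{bt}|^2$ tends to $0$ as $t\to\infty$ and then $b\uparrow1$. If $K_t$ is $\cF_{at}$-measurable with $|K_t|\le1$, and $a<b<1$, then
\[
\E[K_t(P_t-P_{at})N_t]=\E[K_t(P_{bt}-P_{at})N_t]+\E[K_t(P_t-P_{bt})(N_t-N_{bt})].
\]
So the left-hand side tends to $0$. Take $K_t=\exp(i\xi(\sqrt t+\frac\kappa2\log t)\cI_t+i\xi'\cI_t)$. We obtain
\[
\E\Big[\e^{i\xi D_t+i\xi'Z_\infty}\big(\1_{M_t>\frac32\log t+z}-\e^{-c_*\e^zZ_\infty}\big)\Big]\to0 .
\]
Therefore $(Z_\infty,D_t,\ell_t-M_t)\to(Z_\infty,S_{Z_\infty},G)$, with $G$ standard Gumbel and independent of $(Z_\infty,S)$. Finally,
\[
Y_t=-D_t/Z_\infty+\kappa\log Z_\infty+o_\P(1).
\]
For every $z>0$, the variable $S_z/z-\kappa\log z$ has the law of $S_1$. This proves (iii), with $Y^{(a)}$ distributed as $-S_1$.
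\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $a=1/2$, so that $\kappa=0$ and $\theta_t=1$. By (i), $\exp(-\e^{-G_t})=\exp(-\e^{M_t-\ell_t})+o_\P(1/\sqrt t)$. The left-hand side is uniform on $(0,1)$, so $G_t=\ell_t-M_t+o_\P(1/\sqrt t)$. Hence $\cC_t=Y_t+o_\P(1)$, and (iii) concludes.
\end{proof}

\section{Preliminary results on multiplicative functionals}\label{sec:prelim}

In this section $T$ is large, and we put $d=1$ in Model B. Set
\[
m=\lceil(\log T)^2\rceil,\qquad h=2^{-m},\qquad L=10dm,\qquad\sw(x)=(1+|x|/T)\e^{-x}.
\]
Then $h^{-7d}\e^{-L}\le h$, and an error $h^c$ absorbs every power of $T$. The weight $\sw$ is non-increasing and satisfies $\sw(x+x')\le\sw(x)\sw(x')$.

\subsection{Configurations and functionals}

In Model B, a \emph{configuration} $f$ is a finite family of positions, $\int\Phi(f)$ is the sum of $\Phi$ over them, and $f^s$ is the BBM started from $f$ at time $s$. In Model G, it is a function $f\colon\R^d\to(-\infty,\infty]$, bounded below and infinite outside a bounded set. There we put
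\[
\int\Phi(f)=\int_{f<\infty}\Phi(f(x))\dd x,\qquad f^s(x)=(f+X_s)(\e^{-s/2d}x).
\]
The \emph{mass} of $f$ is $\|f\|=\int\sw(f)$. We write $\langle x\rangle$ for one particle at $x$, or for the function equal to $x$ on $[0,1)^d$. Thus $\int\Phi(\langle0\rangle^t)=\int\Phi\dd\nu_t$.

Each point of $f^s$ has an ancestral path. In Model G, the path of the point $\e^{s/2d}x$ is $r\mapsto f(x)+X_r(x)$. In both models, Girsanov's theorem gives the many-to-one formula: for $\Phi\ge0$,
\begin{equation}\label{mto}
\E\int\e^{-f^s}\Phi(\text{path})=\int\e^{-f}\,\E\,\Phi\big((f+B_r)_{r\le s}\big).
\end{equation}

We consider three kinds of functionals, for $0\le\tau\le2T$:
\begin{enumerate}
\item[(a)] $\Theta_\tau(f)=\1\{\inf f^\tau>y\}$, with $|y|\le3\log T$ and $\tau\ge\sqrt T$;
\item[(b)] $\Theta_\tau(f)=\exp(-\int\e^{-f^\tau}F(f^\tau))$, with $\re F\ge0$ and $|F(0)|+\Lip F\le T^4$;
\item[(c)] $\Theta_\tau(f)=\exp(-\lambda Z(f))$, with $\re\lambda\ge0$ and $|\lambda|\le T^4$.
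\end{enumerate}
In (c), $Z(f)$ is the limit of the derivative martingale started from $f$, and $\tau$ plays no role. In Model G it equals $\int\e^{-f}\dd Z$. A pair $(\Theta,\tau)$ from this list is \emph{admissible}, and all estimates are uniform over admissible pairs. Set
\[
U_\tau(f)=1-\E\Theta_\tau(f),\qquad v_\tau(x)=\e^xU_\tau(\langle x\rangle).
\]
Then $\re v_\tau\ge0$, $|v_\tau(x)|\le2\e^x$ and $\E[\Theta_{s+\tau}(f)\mid\cF_s]=1-U_\tau(f^s)$.

When $f$ is cut into pieces, $\Theta_\tau(f)$ is the product of the values on the pieces. These values are independent for distinct particles, or for pieces at distance at least $1$. We will use that, for complex numbers of modulus at most one,
\begin{equation}\label{prod}
\Big|\prod z_i-\prod z_i'\Big|\le\sum|z_i-z_i'|,\qquad\Big|1-\prod z_i-\sum(1-z_i)\Big|\le\sum_{i\ne l}|1-z_i||1-z_l| .
\end{equation}

In Model G, let $K$ be a cube with corner $x_0$ and side $\varepsilon\e^{-s/2d}$, where $\varepsilon\le1$. Let $\Delta_K=\sup_K|X_s-X_s(x_0)|$. The increments of $X_s$ have variance at most $C\e^{s/d}|x-x'|^2$. The inequalities of Dudley and Borell \cite{AT} therefore give
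\begin{equation}\label{osc}
\P(\Delta_K>\varepsilon u)\le C\e^{-cu^2},\qquad u\ge0 .
\end{equation}
This remains true when $\P$ is tilted by $\e^{-pX_s(x_0)}$ with $p\in[0,2]$, because the tilt moves the increments by $O(\varepsilon)$. In particular, $\E\sup_K\e^{-pX_s}\le C\,\E\,\e^{-pX_s(x_0)}$.

\begin{lem}\label{lem:cube}
In Model B, $\E|1-\Theta_\tau(\langle x\rangle)|\le T^C\sw(x)$. In Model G, let $K$ be a cube with side in $[h^4,1]$. Let $f,f'$ be at least $x$ on $K$ and infinite elsewhere, and let $\eta=1\wedge\sup|f-f'|$. Then
\[
\E|\Theta_\tau(f)-\Theta_\tau(f')|\le T^C\eta^{1/2}|K|\,\sw(x).
\]
In case (a), the condition $\tau\ge m^2$ is enough.
\end{lem}

We allow $f'\equiv\infty$, for which $\Theta_\tau(f')=1$. By \eqref{prod}, the estimate can be summed over cubes. In both models it gives $|v_\tau(x)|\le T^C(1+|x|)$.

\begin{proof}
Case (b) follows from \eqref{mto} and the Lipschitz bound on $F$. So does case (a) in Model B, by Markov's inequality.

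For case (c), \eqref{K2} gives $\E[1\wedge uZ_\infty]\le Cu\log(2+1/u)$, which settles Model B. In Model G, choose $s$ with $\e^{-s/2}=|K|$. By \eqref{K4}, $Z(K)$ is at most $\sup_K\e^{-X_s}$ times an independent copy of $Z_\infty$. The first factor has mean at most $C|K|$. By Jensen's inequality,
\begin{equation}\label{ZK}
\E[1\wedge uZ(K)]\le Cu|K|\log\big(2+1/(u|K|)\big).
\end{equation}
Apply this with $u=C\eta|\lambda|\e^{-x}$.

For case (a) in Model G, cut $K$ into at most $C|K|\e^{\tau/2}$ cubes $K'$ of side at most $\e^{-\tau/2d}$. For each of them, let $E$ be the event $\{|\inf_{K'}(f+X_\tau)-y|\le\eta\}$ if $\eta<1$, and $\{x+\inf_{K'}X_\tau\le y\}$ if $\eta=1$. The two indicators agree unless one of these events occurs. Let $\tilde\P$ be the tilt by $\e^{-X_\tau(x_0)}$, where $x_0$ is the corner of $K'$. On $E$ we have $X_\tau(x_0)\le y+1-x+\Delta_{K'}$. Hence
\[
\P(E)\le\e^{-\tau/2+y+1-x}\,\tilde\E[\e^{\Delta_{K'}};E]\le C\e^{-\tau/2+y-x}\,\tilde\P(E)^{1/2}.
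\]
On $K'$, the regression coefficient of $X_\tau$ on $X_\tau(x_0)$ is at least $1/2$. So, for $\eta<1$ and given the residual field, $E$ confines $X_\tau(x_0)$ to an interval of length $4\eta$. Thus $\tilde\P(E)\le C\eta$, and we sum over $K'$. The same regression shows that $\inf f^\tau$ has no atom.
\end{proof}

\subsection{The heat equation}

\begin{lem}\label{lem:add}
In Model G, suppose that $f$ is constant on each of finitely many disjoint cubes of side at least $h$, and infinite elsewhere. Then
\[
\Big|U_\tau(f)-\int\e^{-f}v_\tau(f)\Big|\le T^C\|f\|\big(h+h^{-7d}\|f\|\big).
\]
\end{lem}

\begin{proof}
Tile $\R^d$ by cubes of side $h^2$. The \emph{core} of a tile is the set of its points at distance at least $h^3$ from its boundary. Keep only the cores of the tiles that lie in one of the cubes defining $f$. The discarded part of each cube is covered by cubes of side $h^3$, with relative volume $O(h)$. By Lemma~\ref{lem:cube}, discarding it costs $T^Ch\|f\|$.

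Let $f_1,f_2$ be the restrictions of $f$ to two different cores, and define $s$ by $\e^{-s/2d}=h^3$. The variables $\Theta_\tau(f_1)$ and $\Theta_\tau(f_2)$ are independent given $\cF_{s\wedge\tau}$, or given $\cF_s$ in case (c). Apply Lemma~\ref{lem:cube} to each of them conditionally. Then use the Cauchy--Schwarz inequality and \eqref{osc} with $p=2$. Volumes are multiplied by at most $\e^{s/2}=h^{-3d}$, and we get
\[
\E|1-\Theta_\tau(f_1)||1-\Theta_\tau(f_2)|\le T^Ch^{-6d}\|f_1\|\|f_2\| .
\]
By stationarity, the value of $U_\tau$ at the constant $x$ on a core does not depend on the core. Call it $h^{2d}\pi(x)$, so that $|\pi|\le T^C\sw$. By \eqref{prod},
\[
U_\tau(f)=\int\pi(f)+O\big(T^C(h\|f\|+h^{-6d}\|f\|^2)\big).
\]
The case $f=\langle x\rangle$ compares $\pi(x)$ with $\e^{-x}v_\tau(x)$. Substitute this comparison in the last display, and use $\int\sw(f)^2\le h^{-d}\|f\|^2$.
\end{proof}

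\begin{lem}\label{lem:heat}
If $s\in[0,1]$ and $\tau,\tau-s$ are admissible, then $|v_\tau(x)-p_s*v_{\tau-s}(x)|\le h^cx$ for all $x\ge L$.
\end{lem}

\begin{proof}
In Model B, branch at time $s$ and apply the second inequality in \eqref{prod}. The linear term is $p_s*v_{\tau-s}(x)$ by \eqref{mto}. The remainder is at most $T^C\e^x\sw(x)^2$, because $\E N^2<\infty$.

In Model G, let $f$ equal $x$ on $[0,h)^d$, so that $U_\tau(f)=\E U_{\tau-s}(f^s)$. By Lemma~\ref{lem:cube} and \eqref{osc}, replacing $f^s$ by the constant $x+X_s(0)$ on the same cube costs $h^c\|f\|$. Now apply Lemma~\ref{lem:add} on both sides and divide by $h^d\e^{-x}$. It remains to note that $\E[\e^{s/2-X_s(0)}v_{\tau-s}(x+X_s(0))]=p_s*v_{\tau-s}(x)$.
\end{proof}

Define the averaged solution and the \emph{source} by
\[
\bar v_\tau=\int_0^1p_s*v_{\tau-s}\dd s,\qquad R_\tau=p_1*v_{\tau-1}-v_\tau .
\]
By Lemma~\ref{lem:heat}, $R_\tau(x)$ and $\bar v_\tau(x)-v_\tau(x)$ are $O(h^cx)$ for $x\ge L$. Both $R_\tau(x)$ and $\bar v_\tau(x)$ are $O(\e^x)$ for all $x$. A change of variables in the time integral gives the exact identity
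\begin{equation}\label{duh0}
\bar v_\tau=p_{\tau-\tau_0}*\bar v_{\tau_0}-\int_{\tau_0}^\tau p_{\tau-r}*R_r\dd r .
\end{equation}
Taking its odd part around a point $b$ yields
\begin{equation}\label{duh}
\bar v_\tau(b+x)-\bar v_\tau(b-x)=\int q_{\tau-\tau_0}(x,y-b)\bar v_{\tau_0}(y)\dd y-\int_{\tau_0}^\tau\!\int q_{\tau-r}(x,y-b)R_r(y)\dd y\dd r .
\end{equation}

\subsection{Blocks and the barrier}

In Model B, a \emph{block} is a single particle. In Model G, it is a configuration that is constant on the cubes of the grid $h\Z^d$, and infinite outside one cube of the grid $h^{-1}\Z^d$. A block $g$ is \emph{light} if $\|g\|<\e^{-4L}$, and \emph{heavy} otherwise. A light block takes values above $3L$ and satisfies
\begin{equation}\label{light}
\Big|U_\tau(g)-\int\e^{-g}v_\tau(g)\Big|\le h^c\|g\| .
\end{equation}
This is trivial in Model B, and follows from Lemma~\ref{lem:add} in Model G.

\begin{lem}\label{lem:split}
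Let $f$ be a block and $m^2\le s\le T$. There are $\cF_s$-measurable blocks $g_i$ and a variable $\mathcal E\ge0$ with $\E\mathcal E\le h^c\|f\|$, such that
\[
\Big|1-U_\tau(f^s)-\prod_i(1-U_\tau(g_i))\Big|\le\mathcal E,\qquad\Big|\int\e^{-f^s}\Gamma(f^s)-\sum_i\int\e^{-g_i}\Gamma(g_i)\Big|\le\mathcal E
\]
for all admissible pairs and all $\Gamma$ with $|\Gamma(0)|+\Lip\Gamma\le T^4$. Each value of $g_i$ is the endpoint of an ancestral path, and \eqref{mto} holds for the family $(g_i)$ with $\le$ in place of equality.
\end{lem}

\begin{proof}
In Model B, take the particles of $f^s$. In Model G, call \emph{boxes} the cubes of the grid $h^{-1}\Z^d$. Keep a cube of the grid $h\Z^d$ if it is at distance at least $1$ from the boundary of its box, and if its image under $x\mapsto\e^{-s/2d}x$ lies in a single cube of the grid $h\Z^d$. On each kept cube, replace $f^s$ by its value at the corner. The $g_i$ are the restrictions of the result to the boxes, and they evolve independently.

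The discarded cubes make up a proportion $O(h)$ of the volume. On a kept cube, the oscillation of $f^s$ is of order $h$ by \eqref{osc}. Summing the bounds of Lemma~\ref{lem:cube} over the cubes defines $\mathcal E$, and \eqref{osc} bounds its mean. The same sum controls the second difference.
\end{proof}

For a block $f$ and $s\le2T$, let $\Omega$ be the event that $\inf f^r>-L$ at all integer times $r\le s$ and at $r=s$. In Model G, a union bound over cubes of side $h\wedge\e^{-r/2d}$ and \eqref{osc} give
\begin{equation}\label{barrier}
\P(\Omega^c)\le CTh^{-d}\e^{-L}\|f\|\le h^c\|f\| .
\end{equation}
In Model B this is Markov's inequality. Let $\mathcal B$ be the event that $x+B_r>-L$ at the same times. We use the classical ballot estimates for a Gaussian random walk (see \cite{Shi}):
\begin{equation}\label{ballot}
\begin{gathered}
\P(\mathcal B)\le C(L+|x|)s^{-1/2},\qquad\E[|x+B_s|;\mathcal B]\le C(L+|x|),\\
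\P(\mathcal B,\ x+B_s\in[z,z+1])\le C(L+|x|)(L+|z|)s^{-3/2}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:apriori}
Let $\Sigma=\e^y\tau^{-3/2}$ in case (a), $\Sigma=1+|F(0)|+\Lip F$ in case (b), and $\Sigma=1+|\lambda|$ in case (c). For every block $g$,
\[
\E|1-\Theta_\tau(g)|\le O^*(\Sigma)\int(1+g_+)\e^{-g}.
\]
\end{lem}

\begin{proof}
We may assume $g\ge-L$, since otherwise the right-hand side exceeds $2$. Case (c) follows from \eqref{K2} and \eqref{ZK}. For case (b), and for case (a) in Model B, restrict to $\Omega$ by \eqref{barrier}, then apply \eqref{mto} and \eqref{ballot}.

For case (a) in Model G, restrict to $\Omega$ and argue as in Lemma~\ref{lem:cube}. Consider a cube $K'$ on which $g=x$. Under $\tilde\P$, the path $r\mapsto X_r(x_0)$ is a Brownian motion. With $u=(\log T)^{2/3}$, this cube contributes at most
\[
\e^{-\tau/2+y-x}\Big(\e^u\,\P(\mathcal B,\ x+B_\tau\le y+u)+\tilde\E[\e^{\Delta_{K'}};\Delta_{K'}>u]\Big).
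\]
The first term in the brackets is $O^*(\tau^{-3/2})(1+x_+)$. The second decays faster than any power of $T$.
\end{proof}

The next lemma says that the values of $v$ in the layer $x\le4L$ are determined by its values farther out, and that errors are divided by $H$ on the way.

\begin{lem}\label{lem:stab}
Let $T^{1/10}\le H\le T^{1/3}$. Let $v,v'$ come from two functionals, admissible at all times in $[\tau-H^2,\tau]$ and $[\tau'-H^2,\tau']$ respectively. Then
\[
\sup_{x\le4L}|v_\tau(x)-v'_{\tau'}(x)|\le O^*(H^{-1})\sup_{0\le r\le H^2,\ 3L\le x\le H}|v_{\tau-r}(x)-v'_{\tau'-r}(x)|+h^c .
\]
\end{lem}

\begin{proof}
Let $\delta\le T^C$ be the supremum on the right, and let $n=H^2/m^2$. Define
\[
\cD(r)=\sup_{g\text{ heavy}}|U_{\tau-r}(g)-U'_{\tau'-r}(g)|/\|g\| .
\]
By Lemma~\ref{lem:cube}, $\cD(r)\le T^C$. Fix a heavy block $f$ and apply Lemma~\ref{lem:split} with $s=n$. By \eqref{light}, each $g_i$, light or heavy, satisfies
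\[
|U_{\tau-n}(g_i)-U'_{\tau'-n}(g_i)|\le\int\sw(g_i)\big(\cD(n)+\delta+h^c+T^C\1_{g_i>H}\big).
\]
Use \eqref{prod}, restrict to $\Omega$ by \eqref{barrier}, and apply \eqref{mto}. The part of $f$ above $5L$ has mass at most $h^{-d}\sw(5L)\le h\|f\|$, so it contributes $h^c\|f\|$. For a starting point $x\in[-L,5L]$, we have $\P(\mathcal B)\le Cm^2/H$ and $\E[1+|x+B_n|;\,x+B_n>H]\le h$. Hence
\[
\cD(0)\le Cm^2H^{-1}\big(\cD(n)+\delta\big)+h^c .
\]
The same inequality links $\cD(r)$ to $\cD(r+n)$. Iterating it $m$ times gives $\cD(0)\le O^*(H^{-1})\delta+h^c$. For $-L\le x\le4L$, the block $\langle x\rangle$ is heavy, which gives the claim. For $x<-L$, both solutions are $O(\e^{-L})$.
\end{proof}

\subsection{Conditioning at time \texorpdfstring{$at$}{at}}

\begin{lem}\label{lem:cond}
Let $T=t$ and $s=at$, with $a\in(0,1]$. There are random variables $\mathcal R_t$, with $t^{-\eta}\mathcal R_t\to0$ in probability for every $\eta>0$, that have the following property. Let $(\Theta,\tau)$ be admissible, $\Sigma\in[t^{-4},t^4]$, $\delta\ge0$ and $\Gamma\colon\R\to\mathbb C$. Suppose that $\E|1-\Theta_\tau(g)|\le\Sigma\int(1+g_+)\e^{-g}$ for every block $g$, that $|\Gamma(0)|+\Lip\Gamma\le\Sigma$, and that $|v_\tau-\Gamma|\le\delta$ on $[t^{1/6},\infty)$. Then
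\[
\Big|\E[\Theta_{s+\tau}(\langle0\rangle)\mid\cF_s]-\exp\Big(-\int\e^{-x}\Gamma\dd\nu_s\Big)\Big|\le\mathcal R_t\big(\Sigma t^{-1}+\delta t^{-1/2}\big)
\]
whenever the right-hand side is at most $1$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:split} to $f=\langle0\rangle$, and set
\[
\mathcal W=\sum_i\|g_i\|,\qquad\mathcal L=\sum_i\int(1+|g_i|)\e^{-g_i}\1_{g_i\le t^{1/6}}.
\]
By \eqref{mto} and \eqref{ballot}, $\E[\mathcal W;\Omega]=O^*(t^{-1/2})$ and $\E[\mathcal L;\Omega]=O^*(t^{-1})$. Remove from each $g_i$ its part below $t^{1/6}$. This changes $\prod_i(1-U_\tau(g_i))$ by at most $\Sigma\mathcal L$, and the remaining blocks $g_i'$ are light. By \eqref{light} and \eqref{prod},
\[
\prod_i(1-U_\tau(g_i'))=\e^{-\mathcal V}+O(h^c\mathcal W),\qquad\mathcal V=\sum_i\int\e^{-g_i'}v_\tau(g_i').
\]
Here $\re\mathcal V\ge0$, and $|\mathcal V-\int\e^{-x}\Gamma\dd\nu_s|\le\delta\mathcal W+\Sigma\mathcal L+\mathcal E$. So we may take $\mathcal R_t=C(t\mathcal L+\sqrt t\,\mathcal W+t^5\mathcal E)$.
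\end{proof}

\section{The travelling waves: proof of Proposition~\ref{prop:wave}}\label{sec:wave}

For the functional (c), the solution and its source do not depend on time. They are
\[
w_\lambda(x)=\e^x\big(1-\E\exp(-\lambda\e^{-x}Z_\infty)\big),\qquad R^\lambda=p_1*w_\lambda-w_\lambda .
\]

\begin{lem}\label{lem:wave}
There is $b_0\in\R$ such that, for all $\lambda\ne0$ with $\re\lambda\ge0$,
\begin{gather*}
|R^\lambda(y)|\le C|\lambda|\e^{-c|y-\log|\lambda||},\qquad2\int yR^\lambda(y)\dd y=\psi(\lambda),\\
|w_\lambda(x)-\lambda x+\psi(\lambda)|\le C|\lambda|\e^{-c(x-\log|\lambda|)}\quad\text{for }x\ge\log|\lambda| .
\end{gather*}
\end{lem}

\begin{proof}
Let $|\lambda|=1$. Given a large $x$, apply Lemma~\ref{lem:heat} with $T$ such that $L\le x\le2L$. It shows that $R^\lambda(x)$ and $\bar w_\lambda(x)-w_\lambda(x)$ are $O(\e^{-cx})$, where $\bar w_\lambda=\int_0^1p_s*w_\lambda\dd s$. We have $\bar w_\lambda''=2R^\lambda$, and $\bar w_\lambda$ and $R^\lambda$ are $O(\e^x)$. So $\bar w_\lambda(x)=2\int(x-y)_+R^\lambda(y)\dd y$, and for $x\ge0$,
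\[
w_\lambda(x)=\alpha_0(\lambda)x-\alpha_1(\lambda)+O(\e^{-cx}),\qquad\alpha_l(\lambda)=2\int y^lR^\lambda(y)\dd y .
\]
The identity $w_{\e^s\lambda}(x)=\e^sw_\lambda(x-s)$ extends these bounds to all $\lambda$. It also gives
\[
\alpha_0(\e^s\lambda)=\e^s\alpha_0(\lambda),\qquad\alpha_1(\e^s\lambda)=\e^s\big(\alpha_1(\lambda)+s\alpha_0(\lambda)\big).
\]
Both functions are holomorphic for $\re\lambda>0$, continuous up to $i\R\setminus\{0\}$, and real for $\lambda>0$. A holomorphic function that is constant on rays is constant. Therefore $\alpha_0(\lambda)=c_0\lambda$ and $\alpha_1(\lambda)=\lambda(c_0\log\lambda+b_0)$, with $c_0$ and $b_0$ real.

To find $c_0$, apply Lemmas~\ref{lem:apriori} and \ref{lem:cond} with $\lambda=1$ and $\Gamma(x)=c_0x-b_0$. They give $\E[\e^{-Z_\infty}\mid\cF_t]-\exp(-c_0Z_t+b_0W_t)\to0$ in probability. By \eqref{K1}, $c_0=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wave}]
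Apply Lemma~\ref{lem:cond} with $\Gamma(x)=\lambda x-\psi(\lambda)$. By Lemmas~\ref{lem:apriori} and \ref{lem:wave}, we can take $\Sigma=O^*(\sqrt t)$ and $\delta=h^c$.
\end{proof}

\section{The particles after time \texorpdfstring{$at$}{at}: proof of Proposition~\ref{prop:after}}\label{sec:after}

Let $v_\tau$ be the solution for the functional $\Theta^0$. It is of type (a) with $y=0$, or of type (b) with $F(x)=\e^x\phi(x)$. In both cases $0\le v_\tau(x)\le\e^x\P(M_\tau\le-x)$. At each time $\tau$ we use Section~\ref{sec:prelim} with $T=\tau$, and we write $L(\tau)$ for the corresponding $L$.

Lemma~\ref{lem:apriori} gives $v_\tau(x)=O^*(\tau^{-3/2})(1+x_+)$. Markov's inequality with the exponent $p=1+\tau^{-1/2}$, combined with \eqref{osc} in Model G, gives $v_\tau(x)\le C\e^{-x/\sqrt\tau}$. With Lemma~\ref{lem:heat}, these bounds yield
\begin{equation}\label{Rb}
\int v_\tau\to0,\qquad\int(1+|y|)^3|R_\tau(y)|\dd y=O^*(\tau^{-3/2}).
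\end{equation}
The region $|y|\ge L(\tau)$ contributes less than any power of $1/\tau$ to the last integral. The difference $\bar v_\tau-v_\tau$ is equally small on $[L(\tau),\infty)$.

Fix a large $\tau_0$. Integrating \eqref{duh0} in space and letting $\tau\to\infty$ shows that $\int\bar v_{\tau_0}=\int_{\tau_0}^\infty\!\int R_r$. Hence the number
\[
A=\sqrt{\frac2\pi}\,\Big(\int(y-b)\bar v_{\tau_0}(y)\dd y-\frac12\int_{\tau_0}^\infty n_b(r)\dd r\Big),\qquad n_b(r)=2\int(y-b)R_r(y)\dd y,
\]
does not depend on $b$.

Let $|b|\le L(\tau)/2$ and $x\ge3L(\tau)$. In \eqref{duh}, replace $q_u(x,y-b)$ by $2(y-b)j_u(x)$. By \eqref{A3} and \eqref{Rb}, the error is $O^*(\tau^{-2})$ for the initial term and the times $r\le\tau/2$. It is $O^*(\tau^{-3/2}x^{-2}+\tau^{-2})$ for the later times. Since $|\partial_uj_u|\le Cu^{-2}$, we obtain
\begin{equation}\label{master}
v_\tau(b+x)=\sqrt{2\pi}A\,j_\tau(x)-\int_{\tau_0}^\infty(j_{\tau-r}-j_\tau)(x)\,n_b(r)\dd r+O^*\big(\tau^{-2}+\tau^{-3/2}x^{-2}\big).
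\end{equation}
For $1<p<2$, the bounds $j_u\le C/u$, $|\partial_uj_u|\le Cu^{-2}$ and $\int j_u\dd u=1$ give
\begin{equation}\label{jp}
\sup_{x>0}\int_0^\infty|j_{\tau-r}-j_\tau|(x)\,r^{-p}\dd r\le C_p\tau^{-p}.
\end{equation}
We use \eqref{master} twice.

First take $b=0$ and only the bound \eqref{Rb}. For $3L(\tau)\le x\le\tau^{1/3}$ we get
\[
v_\tau(x)=A\tau^{-3/2}x+O^*(\tau^{-3/2}).
\]
In particular $A\ge0$. Put $\lambda=A\tau^{-3/2}$ and $H=\tau^{1/3}$. By Lemma~\ref{lem:wave}, $v_{\tau-r}-w_\lambda=O^*(\tau^{-3/2})$ on $[3L,H]$, for all $r\le H^2+1$. Lemma~\ref{lem:stab} then shows that $v_\tau-w_\lambda$ and $v_{\tau-1}-w_\lambda$ are $O^*(\tau^{-11/6})$ on $(-\infty,4L]$. So $R_\tau-R^\lambda=O^*(\tau^{-11/6})$ on $[-L,L]$, and by Lemma~\ref{lem:wave},
\[
n_b(\tau)=\psi(\lambda)-b\lambda+O^*\big((1+|b|)\tau^{-11/6}\big).
\]

Now insert this in \eqref{master}, with $b=-y$ and $|y|\le3\log\tau$. Note that $\e^y(\psi(\lambda)+y\lambda)=\psi(\e^y\lambda)$. Extending the integral down to $0$ costs $O^*(\tau^{-2})$. By \eqref{jp}, uniformly in $x\ge\tau^{1/6}$,
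\[
\e^yv_\tau(x-y)=\sqrt{2\pi}A\e^yj_\tau(x)-\int_0^\infty(j_{\tau-r}-j_\tau)(x)\,\psi(A\e^yr^{-3/2})\dd r+O^*(\e^y\tau^{-11/6}).
\]
The left-hand side is the solution for the functional $\Theta^y$. Take $\tau=(1-a)t$ and $y=\frac32\log t+z$, and substitute $r=tu$. Since $\psi(\beta\lambda)=\beta\psi(\lambda)+\beta\lambda\log\beta$, the right-hand side is $\Gamma(x)+O^*(\e^zt^{-1/3})$, where
\[
\Gamma(x)=\big[\beta(\sqrt t\,g_0-g_1)-\beta\log\beta\;g_2\big](x/\sqrt t).
\]
Apply Lemma~\ref{lem:cond} with $\delta=O^*(\e^zt^{-1/3})$ and, by Lemma~\ref{lem:apriori}(a), $\Sigma=O^*(\e^z)$. The resulting error is $\mathcal R_t\,O^*(\e^zt^{-5/6})$. With probability tending to one, it is at most $t^{-2/3}$ throughout the stated range of $z$. \qed

\section{The particles before time \texorpdfstring{$at$}{at}: proof of Proposition~\ref{prop:before}}\label{sec:before}

Take $T=t$ and $H=t^{1/10}$, and let $v$ be the solution for the functional (b). We use forward time, and write $V(r,x)=v_{s-r}(x)$ and $R(r,x)=R_{s-r}(x)$. The goal is to show that $V(0,0)\to w_{\lambda_*}(0)$. Set
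\[
\Lambda_0(r)=\sqrt t\,\chi(r/t),\qquad\rho(r)=1+r/\sqrt t,\qquad\alpha(r)=\sup_{x\le4L}|V(r,x)| .
\]
Then $|\Lambda_0(r)|\le Cr/\sqrt t$. By Lemma~\ref{lem:apriori}, $\alpha(r)=O^*(\sqrt t)$. For $|y|\le L$ we have $|R(r,y)|\le\alpha(r)+\alpha(r+1)+h^c$.

We apply \eqref{duh} with $\tau_0=1$ and $b=0$. We have $v_0(x)=\e^x(1-\exp(-\e^{-x}F(x)))$. By Lemma~\ref{lem:heat}, $\bar v_1-p_1*(F\1_{(0,\infty)})$ is therefore $O(h^c|y|)$ outside $[-2L,2L]$, and it is $O^*(\sqrt t)$ inside. So the first term of \eqref{duh} is
\[
\int_0^\infty q_{s-r}(x,y)F(y)\dd y+O^*\big(\sqrt t\,x\,(s-r)^{-3/2}\big).
\]
Use \eqref{A3} with the roles of $x$ and $y$ exchanged. For $r\le s-H^3$ and $3L\le x\le H$, we get
\begin{equation}\label{fw}
V(r,x)=x\Lambda(r)-\int_r^{s-1}\!\int_{-L}^Lq_{r'-r}(x,y)R(r',y)\dd y\dd r'+O^*\Big(\frac{\sqrt t\,H^3}{s-r}\Big).
\end{equation}
We use this formula three times, with increasing precision.

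\paragraph{Step 1: the size of the solution in the layer.}
Let $\cM=1+\sup_{r\le s}\alpha(r)/\rho(r)$, which is finite. We have
\[
\alpha(r+u)\le\cM\rho(r)+O^*(1)\min\big(\cM u/\sqrt t,\sqrt t\big),\qquad\int_0^\infty\min\big(\cM u/\sqrt t,\sqrt t\big)\frac{\mathrm du}{u^{3/2}}=4\sqrt{\cM}.
\]
By \eqref{A1}, the double integral in \eqref{fw} is $O^*(\cM\rho(r)+H\sqrt{\cM})$. For $r\le s/2$, apply Lemma~\ref{lem:stab} with $v'=0$, and use \eqref{H1}. This gives
\[
\alpha(r)=O^*\big(\rho(r)(1+\cM/H)+\sqrt{\cM}\big).
\]
For $r\ge s/2$, we already know that $\alpha(r)=O^*(\rho(r))$. Thus $\cM=O^*(1+\cM/H+\sqrt{\cM})$, and so $\cM=O^*(1)$.

\paragraph{Step 2: the shape of the solution in the layer.}
By Step 1, \eqref{fw} and \eqref{H1}, for $r\le s-H^3$ and $3L\le x\le H$,
\[
V(r,x)=x\Lambda_0(r)+O^*(H+r/\sqrt t).
\]
By Lemma~\ref{lem:wave}, $w_{\Lambda_0(r)}(x)$ satisfies the same estimate. Over a time $H^2+1$, the product $x\Lambda_0$ changes by $O(H^3/\sqrt t)=o(1)$. Lemma~\ref{lem:stab} therefore shows that, for $r\le s-2H^3$, both $V(r,\cdot)$ and $V(r+1,\cdot)$ are within $O^*(1+r/(H\sqrt t))$ of $w_{\Lambda_0(r)}$ on $(-\infty,4L]$. By Lemma~\ref{lem:wave},
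\begin{equation}\label{mom}
2\int_{-L}^LyR(r,y)\dd y=\psi(\Lambda_0(r))+O^*\Big(1+\frac r{H\sqrt t}\Big).
\end{equation}

\paragraph{Step 3: the amplitude at time zero.}
Let $r\le H^2$ and $3L\le x\le H$. We have $|\Lambda'(r)|=O^*(t^{-1/2})$ there, so $x\Lambda(r)=x\Lambda(0)+o(1)$. We split the time integral in \eqref{fw} into three parts.

For $r'\le\sqrt t$, the source is $O^*(1)$ by Step 1. By \eqref{A1}, this part is $O^*(1)$. For $r'\ge s-2H^3$, the contribution is $O^*(H^4/t)$. In between, \eqref{A2} gives
\[
q_{r'-r}(x,y)=\frac{2xy}{\sqrt{2\pi}\,r'^{3/2}}\big(1+O(H^2/r')\big).
\]
By \eqref{mom} and Step 1, this part equals $x\int\psi(\Lambda_0)\dd\varpi$ over the same range, up to
\[
O^*(H)\int_{\sqrt t}^s\Big(1+\frac{r'}{H\sqrt t}+\frac{H^2}{\sqrt t}\Big)\frac{\mathrm dr'}{r'^{3/2}}=O^*(1).
\]
For $r'\le\sqrt t$ we have $|\psi(\Lambda_0(r'))|\le C(r'/\sqrt t)^{3/4}$. So extending the integral of $\psi(\Lambda_0)$ to $[0,s]$ costs $O^*(Ht^{-1/4})$. By scaling and \eqref{H2},
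\[
V(r,x)=x\Big(\Lambda(0)-\int_0^s\psi(\Lambda_0)\dd\varpi\Big)+O^*(1)=x\lambda_*+O^*(1)=w_{\lambda_*}(x)+O^*(1).
\]
A last application of Lemma~\ref{lem:stab} gives $V(0,0)=w_{\lambda_*}(0)+O^*(1/H)$. \qed

\appendix

\section{Some formulae for the heat kernel}\label{app}

Let $x,u>0$ and $y\in\R$. For $y>0$, $q_u(x,y)$ is the transition density of Brownian motion killed at $0$, and $u\mapsto j_u(x)$ is the density of the hitting time of $0$ from $x$. The Green function of this process, together with the identity
\[
q_u(x,y)=-\frac12\int_{-x}^x\int_{-y}^yp_u''(z+z')\dd z'\dd z,
\]
gives
\begin{gather}
\int_0^\infty|q_u(x,y)|\dd u=2(x\wedge|y|),\qquad|q_u(x,y)|\le Cx|y|u^{-3/2},\label{A1}\\
q_u(x,y)=\frac{2xy}{\sqrt{2\pi}\,u^{3/2}}\Big(1+O\Big(\frac{x^2+y^2}u\Big)\Big).\label{A2}
\end{gather}
By Taylor's formula,
\begin{equation}\label{A3}
|q_u(x,y)-2yj_u(x)|\le|y|^3\sup_{|z|\le|y|}|p_u'''(x+z)|,\qquad|p_u'''(z)|\le\frac{C|z|}{(u+z^2)^{5/2}}\le\frac C{u^2}.
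\end{equation}
Since $\partial_uj_u=-\frac12p_u'''$, we also have $|\partial_uj_u|\le Cu^{-2}$. Direct integration and the semigroup property give
\begin{equation}\label{A4}
2\int_0^\infty j_u=\sqrt{\frac2{\pi u}},\qquad2\int_0^\infty yj_u(y)\dd y=1,\qquad2\int_0^\infty j_uj_{u'}=\frac1{\sqrt{2\pi}\,(u+u')^{3/2}} .
\end{equation}
In particular, $2\int_0^\infty j_{a-u}\,g_0=\omega(u)$ for $0\le u<a$.

The functions $g_1$ and $g_2$ are bounded, by the estimates used for \eqref{jp}. To see that they are Lipschitz, differentiate under the integral sign away from $u=1-a$. Near that point, first integrate by parts, using $\int_0^{u'}j_u(x)\dd u=\P(|B_{u'}|>x)$. The derivative of this probability in $x$ is $O(u'^{-1/2})$, which is integrable.

The function
\[
\Phi(r)=\frac{2(2r-1)}{\sqrt{r(1-r)}}+\frac2{\sqrt r}
\]
is the primitive of $(\omega(r)-1)r^{-3/2}$ that vanishes at $0$. Hence
\begin{equation}\label{A5}
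\int k_a\dd\varpi=\kappa(a),\qquad\int|k_a|\dd\varpi=\kappa(a)+\frac4{\sqrt{2\pi a}} .
\end{equation}
An integration by parts gives
\[
\int_0^\infty k_1(r)\log\frac1r\,\frac{\mathrm dr}{r^{3/2}}=\int_0^1\Phi(r)\frac{\mathrm dr}r+4=(4\pi-4)+4=4\pi,
\]
that is, $\int k_1(r)\log(r^{-3/2})\,\varpi(\mathrm dr)=3\sqrt{2\pi}$. By \eqref{A4},
\[
2\int_0^\infty j_ag_2=\int k_{1-a}\dd\varpi,\qquad2\int_0^\infty j_ag_1=\int k_{1-a}(u)\big(\log(u^{-3/2})+b_0\big)\varpi(\mathrm du).
\]
Using $\kappa(1-a)=-\kappa(a)$, and substituting $r=1-u$ on $(1-a,1)$, we conclude that
\begin{equation}\label{A6}
2\int_0^\infty j_ag_2=-\kappa(a),\qquad2\int_0^\infty j_ag_1=3\sqrt{2\pi}-b_0\kappa(a)-\int_0^a\omega\log\omega\dd\varpi .
\end{equation}

\end{document}
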